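# Dimension-free gap theorems for minimal cones, Einstein manifolds and geometric flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every singular minimal cone, of any dimension and codimension, has density at least $1+\frac{3}{16e}$. The same bound holds for the entropy of every nonflat self-shrinker. So the density thresholds in the regularity theorems of Allard and White can be taken to be an absolute constant. The same method gives an explicit gap, independent of dimension, for the volume of positive Einstein manifolds, the asymptotic volume ratio of Ricci-flat manifolds, and the entropy of Ricci shrinkers.

## 1. Introduction

By Allard's theorem [1], a singular $n$-dimensional minimal cone in $\mathbb R^N$ has density at least $1+\varepsilon(n,N)$. Ilmanen and White [20] proved the dimension-free bound $\sqrt2$ for topologically nontrivial area-minimizing hypercones with an isolated singularity. Their Problem 6 asks for lower density bounds for minimal or area-minimizing cones of higher codimension. We prove a dimension-free bound for all minimal cones.

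Put $\Phi(x,t)=(4\pi t)^{-n/2}e^{-|x|^2/4t}$. The entropy of $M^n\subset\mathbb R^N$ is $\lambda(M)=\sup_{y,t}\int_M\Phi(x-y,t)$. A flow is *proper* if its spacetime map is proper.

**Theorem A.** Let $\theta_0=1+\frac3{16e}=1.0689\ldots$. The following hold in all dimensions and codimensions.

1. A nonzero stationary integral varifold cone other than a multiplicity-one plane has density at least $\theta_0$. Hence a stationary integral varifold is smooth near every point of its support with density less than $\theta_0$.
2. A closed minimal immersed $\Gamma^m$ in a unit sphere, other than an embedded great sphere, satisfies $\operatorname{vol}\Gamma\ge\theta_0\operatorname{vol}S^m$.
3. A smooth proper ancient mean curvature flow with $A\not\equiv0$ satisfies $\sup_t\lambda(M_t)\ge\theta_0$. In particular, a properly immersed self-shrinker with $A\not\equiv 0$ has entropy at least $\theta_0$.
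4. At the first singular time of a closed mean curvature flow, every singular point has Gaussian density at least $\theta_0$.

For the intrinsic version, recall Perelman's invariant
$$\nu(g)=\inf\Big\{\int\big[\tau(4|\nabla\varphi|^2+R\varphi^2)-\varphi^2\log\varphi^2\big]-\tfrac n2\log(4\pi\tau)-n\Big\},$$
where $\tau>0$, $\varphi\in C_c^\infty$ and $\int\varphi^2=1$. Call a Ricci flow *complete* if $g(t)+dt^2$ is complete over each compact time interval. No curvature bound is assumed.

**Theorem B.** Let $\varepsilon_0=1/32000$. The following hold for connected manifolds of every dimension at least two.

1. A nonflat complete ancient Ricci flow satisfies $\inf_t\nu(g(t))\le-\varepsilon_0$.
2. A complete Ricci-flat manifold other than $\mathbb R^n$ has asymptotic volume ratio at most $e^{-\varepsilon_0}$.
3. Let $\operatorname{Ric}+\nabla^2f=g/2$ be a complete nonflat shrinker, normalized by $R+|\nabla f|^2=f$. Then $\int(4\pi)^{-n/2}e^{-f}\le e^{-\varepsilon_0}$.
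4. A closed manifold $\Gamma^m$ with $\operatorname{Ric}=(m-1)g$, other than the round sphere, satisfies $\operatorname{vol}\Gamma\le e^{-\varepsilon_0}\operatorname{vol}S^m$.

### Previous results

*Minimal submanifolds of spheres.* Cheng, Li and Yau [10] gave an explicit volume gap that decays rapidly in $m$. Ge and Li [14] obtained a gap of order $m^{-3}$. The heat-trace bounds of Wang and Xie [29] give a gap of order $m^{-2}$ in fixed codimension. They give the Clifford volume as a lower bound for linearly full immersions in $S^N$ with $N\ge3m-1$ and $m\ge4$. In codimension one, a recent preprint [27] proves the sharp Solomon–Yau bound by methods specific to hypersurfaces.

In those last two ranges the known bounds are stronger than Theorem A(2). In each fixed codimension greater than one, all previous gaps known to me tend to zero as $m\to\infty$.

*Mean curvature flow.* The gaps of Brakke and White [31] depend on the dimensions. Sharp bounds are known for special classes, including closed shrinking hypersurfaces [12], shrinkers in $\mathbb R^3$ [7], and shrinking two-spheres in any codimension [30].

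*Ricci curvature.* Gaps $\varepsilon(n)>0$ were obtained by compactness arguments. They are due to Anderson [3] for Ricci-flat manifolds, Yokota [32] for ancient flows and shrinkers (see also [16, 26]), and Honda–Mondello [17] for positive Einstein manifolds. Honda and Mondino [18] ask for the optimal constants $C_{A,0}(n)$ and $C_{A,1}(n)$ in B(2) and B(4). Theorem B bounds both explicitly and uniformly away from $1$.

The new content of both theorems is the independence of dimension. I do not claim that the constants are optimal. The Simons cones show that the best universal constant in Theorem A is at most $\sqrt2$. The products $S^k\times S^k$ show that the one in B(4) is at least $\sqrt{2/e}$.

### Method

Le and Sesum [24] rescale a singularity to a self-shrinker, and they prove a gap theorem by integrating a Simons-type identity against the Gaussian weight. Their threshold $|A|^2<1$ is dimension-free because neither the identity nor the Gaussian integration involves $n$.

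Our argument also involves Simons' identity and a Gaussian weight, with a hypothesis on density in place of one on curvature. We center the Gaussian at a point of maximal curvature and integrate a chain of Bochner and Simons identities against it. This bounds the heat operator of the Gaussian density, as a function of its center, from below by curvature.

Ge and Li [14] also estimate a monotonicity defect at a point of maximal curvature. They use pointwise jet estimates, which lose powers of $n$. The time-weighted combinations below follow the Bernstein technique as used by Ecker–Huisken and Shi. Section 3 sharpens the inequality $\square\mathcal N\le0$ of Bamler [6], whose defect is studied by Chow and Koirala [11].

Throughout, $\square=\partial_t-\Delta$, and all tensor norms are full Hilbert–Schmidt norms.

## 2. Submanifolds

Write $S=|A|^2$. We treat two settings together.

- **(F)** $M_t^n\subset\mathbb R^N$, $0\le t\le T$, is a smooth proper mean curvature flow with bounded entropy, and $S\le V$ for a constant $V$.
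- **(C)** $M_t=C\setminus\{0\}$ is the static minimal cone over a smooth closed link, with $n\ge3$. Here $r=|x|$, $\kappa=\max_{r=1}S>0$ and $V=\kappa/r^2$. Again $S\le V$.

For a point $p$ of $M_t$ with position $y$, define
$$\Theta(p,t)=\int_{M_0}\Phi(x-y,t)\,d\mu_0(x).$$

**Proposition 2.1.** In both settings, at every point with $t>0$,
$$\Theta\ \ge\ 1+\tfrac t2\,S\,e^{-8tV/3}.$$

The proof needs two lemmas. The first is the weighted form [13] of Huisken's monotonicity formula [19].

**Lemma 2.2.** Let $G$ be $C^2$ for times in $[t_0,t]$, with $0\le G\le c(1+|x|^2)$ and $\square G\le0$. Then
$$G(p,t)\le\int_{M_{t_0}}G\,\Phi(x-y,t-t_0).$$

*Proof.* The function $\rho=\Phi(x-y,t-s)$ satisfies $(\partial_s+\Delta-|H|^2)\rho\le0$. So for a compactly supported ambient cutoff $\chi\ge 0$ equal to $1$ near $y$,
$$\frac d{ds}\int G\chi\rho\le\int G\big[\rho\,(\partial_s+\Delta)\chi+2\nabla\chi\cdot\nabla\rho\big].$$
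The error from a cutoff at infinity tends to zero, since $H$ and the area ratios are bounded. In (C), cutting off the vertex at radius $\delta$ costs $O(\delta^{n-2})$. Finally, $\liminf_{s\uparrow t}\int G\chi\rho\ge G(p,t)$. ∎

Fix an orthogonal projection $\Pi$ of $\mathbb R^N$ of rank $N-n$. For an orthonormal tangent frame $e_i$, put $\eta=\sum_i|\Pi e_i|^2$.

**Lemma 2.3.** Let $(a,b)=(3,4)$, except in setting (C) with $n=3$, where we take $a=b=51/16$. For every constant $\alpha\ge0$,
$$\square(e^{-\alpha V}S)\le aVe^{-\alpha V}S,\qquad \square(e^{-\alpha V}\eta)\le e^{-\alpha V}(-2S+bV\eta).$$

*Proof.* In terms of the shape operators $A_\xi$ of an orthonormal normal frame, Simons' identity (see [4]) reads
$$\square S=-2|\nabla A|^2+2\sum_{\xi,\zeta}\big(\langle A_\xi,A_\zeta\rangle^2+|[A_\xi,A_\zeta]|^2\big).$$
By the Li–Li inequality for symmetric matrices [25], the sum is at most $\frac32S^2$. Thus
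$$\square S\le-2|\nabla A|^2+3S^2.\tag{2.1}$$

Put $B_{ij}=\sum_k\langle A_{ik},A_{jk}\rangle$, so that $B\ge0$ and $\operatorname{tr}B=S$. The Gauss equation gives $\partial_tg+2\operatorname{Ric}=-2B$. Since $\square(\Pi x)=0$, Bochner's formula gives
$$\square\eta=-2\sum|\Pi A_{ij}|^2+2\sum B_{ij}\langle\Pi e_i,e_j\rangle.$$
The trace of $I-\Pi$ over the normal space is $n-(n-\eta)=\eta$. Hence $|\Pi\xi|^2\ge(1-\eta)|\xi|^2$ for every normal vector $\xi$, and
$$\square\eta\le-2S+4S\eta.\tag{2.2}$$
This proves the lemma in (F).

In (C) with $n=3$, the shape operators are trace-free and act on a common two-plane. So $B\le\frac12Sg$, and the $4$ in (2.2) improves to $3$.

On any cone, $A(\partial_r,\cdot)=0$ and $\nabla_{\partial_r}A=-A/r$. The Codazzi equation therefore gives $|\nabla A|^2\ge3S/r^2$. Also $\Delta r^{-2}=(8-2n)r^{-4}$. At a maximum of $S$ on the link, (2.1) yields $(8-2n)\kappa\ge6\kappa-3\kappa^2$. This is the known bound
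$$\kappa\ge\tfrac23(n-1).\tag{2.3}$$

Put $z=\alpha V$ and $E=e^{-z}$. Then
$$\partial_rE=\frac{2z}rE,\qquad\Delta E=\frac{4z^2+(2n-8)z}{r^2}E,\qquad\partial_rS=-\frac{2S}r,\qquad\partial_r\eta=0.$$
Consequently
$$\square(ES)\le ES\Big[3V-\frac{4z^2+(2n-16)z+6}{r^2}\Big],\qquad
\square(E\eta)=E\,\square\eta-E\eta\,\frac{4z^2+(2n-8)z}{r^2}.$$
For $n\ge4$ both numerators are nonnegative. For $n=3$ both are at least $-\frac14$, and $\frac1{4r^2}\le\frac3{16}V$ by (2.3). ∎

*Proof of Proposition 2.1.* Put $s=tV$, $\beta=(a+b)/3$ and $\gamma=(a+\beta)/2$. The two choices of $(a,b)$ give $\gamma=8/3$ and $\gamma=85/32$, so $\gamma\le8/3$. We repeatedly use $1+v\le e^v$.

**Step 1: curvature forces height.** Fix $(p,t_1)$ with position $y$, and let $\Pi$ be the projection onto the normal space there. The function $h=|\Pi(x-y)|^2$ satisfies $\square h=-2\eta$. Set
$$G=h+2te^{-bs/2}\eta+2t^2e^{-\beta s}S.$$
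Then $0\le G\le|x-y|^2+ct$. By Lemma 2.3,
$$\square G\le2\eta\Big[\big(1+\tfrac b2s\big)e^{-bs/2}-1\Big]+4tS\Big[\big(1+\tfrac{a-\beta}2s\big)e^{-\beta s}-e^{-bs/2}\Big]\le0,$$
because $\beta-\frac{a-\beta}2=\frac b2$. Lemma 2.2 now gives
$$\int_{M_0}|\Pi(x-y)|^2\,\Phi(x-y,t_1)\ \ge\ \big(2t^2e^{-\beta s}S\big)(p,t_1).\tag{2.4}$$

**Step 2: height forces density.** The restriction of an ambient function $F(y,t)$ to the flow satisfies $\square F=F_t-\sum_iD^2F(e_i,e_i)$. Apply this to $\Phi(x-y,t)$ as a function of $(y,t)$. The terms containing $n$ cancel, and (2.4) gives
$$\square\Theta=\int_{M_0}\frac{|(x-y)^\perp|^2}{4t^2}\,\Phi(x-y,t)\ \ge\ \tfrac12e^{-\beta s}S.$$
Here $\perp$ denotes the normal projection at $(p,t)$. On the other hand, Lemma 2.3 gives
$$\square\big(\tfrac t2e^{-\gamma s}S\big)\le\tfrac12\big(1+(a-\gamma)s\big)e^{-\gamma s}S\le\tfrac12e^{-\beta s}S.$$
Thus $U=1+\frac t2e^{-\gamma s}S-\Theta$ satisfies $\square U\le0$.

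Lemma 2.2 with $G=1$ gives $\Theta\ge1$, so $U\le\frac12se^{-\gamma s}$. Hence $(U_+)^3$ is a bounded $C^2$ subsolution. It tends to zero as $t\downarrow0$, uniformly in (F) and pointwise in (C). Apply Lemma 2.2 to it and let $t_0\downarrow0$. This gives $U\le0$. ∎

At a point where $S=V$ and $t=3/(8V)$, Proposition 2.1 says
$$\Theta\ge\theta_0.\tag{2.5}$$

### Proof of Theorem A

**(1)** We use induction on $n$. A one-dimensional stationary integral cone is a union of rays, and its density is half their number counted with multiplicity. So it is a multiplicity-one line or has density at least $3/2$.

Let $n\ge2$, and let $C$ have density $\theta<\theta_0$. A tangent cone at a nonzero point of its support splits as $\mathbb R\times C'$, where $C'$ has density at most $\theta$. By induction it is a multiplicity-one plane. Allard's theorem then shows that the link of $C$ is smooth, closed and of multiplicity one.

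If the link is totally geodesic, as it must be when $n=2$, then $C$ is a union of planes. Since $\theta<2$, it is a single plane. Otherwise we are in setting (C). The monotonicity formula gives $|C\cap B_R(y)|\le\theta\,\omega_nR^n$ for all $y$ and $R$, so $\Theta\le\theta$ everywhere. This contradicts (2.5).

The last assertion follows by taking a tangent cone and applying Allard's theorem.

**(2)** Apply (1) to the cone over $\Gamma$, whose density is $\operatorname{vol}\Gamma/\operatorname{vol}S^m$.

**(3)** We may assume $\Lambda=\sup_t\lambda(M_t)<\infty$. For each $j$ there is a point with position $y_j$, time $t_j$ and curvature $S=Q_j>0$ such that
$$S\le(1+1/j)Q_j\quad\text{in }B\big(y_j,jQ_j^{-1/2}\big)\times[t_j-j/Q_j,\,t_j].\tag{2.6}$$
To find it, start at any point with $S>0$, and whenever (2.6) fails move to a point violating it. The curvature grows geometrically, so the displacements in space and time are summable. By properness and smoothness the process stops.

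Translate $(y_j,t_j)$ to the origin and rescale so that $Q_j=1$. By interior estimates and the area bounds, a subsequence converges smoothly to a proper ancient flow. The limit has $S\le1$, has $S=1$ at the spacetime origin, and has entropy at most $\Lambda$. Applying (2.5) on the time interval $[-3/8,0]$ gives $\Lambda\ge\theta_0$.

A self-shrinker $\Sigma$ generates the ancient flow $\sqrt{-t}\,\Sigma$, which gives the last assertion.

**(4)** We argue as in [31]. Let $X$ be a singular spacetime point. Start the selection in (2.6) at points tending to $X$ with $S\ge j^6$. The total displacement is $O(1/j)$, so $(y_j,t_j)\to X$. We obtain a limit flow as in (3), and by (2.5) some time slice of it has entropy at least $\theta_0$.

Each Gaussian integral of the limit is a limit of Gaussian density ratios of the original flow, with centers tending to $X$ and scales tending to zero. By Huisken's monotonicity formula it is at most the Gaussian density at $X$. ∎

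## 3. Ricci flows and Einstein manifolds

Again there are two settings.

- **(F′)** $(M^n,g(t))$, $0\le t\le T$, is a complete Ricci flow of bounded geometry, and $|\mathrm{Rm}|\le V$ for a constant $V>0$.
- **(C′)** $M$ is the static punctured Ricci-flat cone over a closed Einstein manifold $\Gamma^{n-1}$, with $n\ge5$. Here $\kappa=\max_{r=1}|\mathrm{Rm}|>0$, $V=\kappa/r^2$, and $\theta=\operatorname{vol}\Gamma/\operatorname{vol}S^{n-1}$.

Let $K(x,t;y)$ be the heat kernel from time $0$, and let $dy$ be the volume measure at time $0$. The pointed Nash entropy is
$$\mathcal N(x,t)=-\int K\log K\,dy-\tfrac n2\log(4\pi et).$$

**Proposition 3.1.** In both settings,
$$\mathcal N\ \le\ -\frac{t^2|\mathrm{Rm}|^2}{80\,(1+5tV)^4}.$$

### Standard facts

The unspecified constants in the following facts may depend on $M$. They do not enter the final estimate.

**(H1)** The kernel has unit mass and satisfies a Gaussian upper bound. In particular, the integral defining $\mathcal N$ converges locally uniformly. If $u_0\in C_c^\infty(M)$, then $u=\int Ku_0\,dy$ and $\nabla u$ are bounded.

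For (F′), see [9, 16]. In (C′), the completed cone is an $\mathrm{RCD}(0,n)$ space [23], and the statements follow from [2, 22]. Interior estimates for $\nabla u$ then give $|\nabla^2u|^2\le c(t^{-1}+V)$ in both settings.

**(H2)** Let $G$ be continuous and bounded above on $M\times(0,T]$, with $\square G\le0$ in the viscosity sense. If $\limsup G\le0$ at every point of $M\times\{0\}$, then $G\le0$.

In (F′) this is the usual maximum principle. In (C′), compare with the strict supersolution $\delta\,(r^{2-n}+r^2+(2n+1)t)$ and let $\delta\downarrow0$.

**(H3)** In (F′), $\inf_t\nu(g(t))\le\mathcal N\le0$. In (C′), $\log\theta\le\mathcal N\le0$.

In (F′), $\mathcal N$ is the time average of Perelman's $\mathcal W$-entropy of the conjugate heat kernel. That entropy lies between $\inf_t\nu(g(t))$ and $0$ [16, 28].

In (C′), the Li–Yau inequality [21] gives $\int|\nabla_yK|^2/K\,dy\le n/2t$, so $\mathcal N$ is nonincreasing in $t$. It tends to $0$ as $t\downarrow0$ because $x$ is a smooth point. As $t\to\infty$, scaling and continuity of the kernel show that it tends to its value at the vertex. There $K=\theta^{-1}(4\pi t)^{-n/2}e^{-r^2/4t}$, so that value is $\log\theta$.

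### Differential inequalities

Let $u:M\times[0,T]\to\mathbb R^n$ solve $\square u=0$, and put $Z=\nabla u$. Let $\sigma_1\le\dots\le\sigma_n$ be the singular values of $Z$, and let $\|Z\|_1=\sum\sigma_i$. In Uhlenbeck's evolving orthonormal frames (see [15]),
$$\square Z=0,\qquad\square\nabla_i\nabla_ju=2R_{ikjl}\nabla_k\nabla_lu,$$
$$\square R_{ijkl}=R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}.$$
Each contraction is a matrix product, so its norm is at most the product of the norms. Hence $\square|u|^2=-2|Z|^2$, $\square|Z|^2=-2|\nabla Z|^2$, and
$$\square|\nabla Z|^2\le-2|\nabla^2Z|^2+4V|\nabla Z|^2,\qquad
\square|\mathrm{Rm}|^2\le-2|\nabla\mathrm{Rm}|^2+10V|\mathrm{Rm}|^2.\tag{3.1}$$

The function $Z\mapsto\operatorname{tr}(Z^*Z+\delta I)^{1/2}$ is smooth and independent of the frame. It is convex, being the nuclear norm of $Z$ stacked on $\sqrt\delta\,I$. So it is a subsolution along $Z$. Letting $\delta\downarrow0$ gives, in the viscosity sense,
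$$\square\|Z\|_1\le0.\tag{3.2}$$

Next, $T_{ijk}=\nabla_i\nabla_j\nabla_ku$ is symmetric in $j,k$. Expanding the squares gives
$$\sum|T_{ijk}-T_{jik}|^2+\sum|T_{ijk}+T_{jki}+T_{kij}|^2=3|T|^2.$$
By the Ricci identity the first sum equals $\sum_{ijk}|R_{ijkl}\nabla_lu|^2$. Therefore
$$|\nabla^2Z|^2\ge\tfrac13\sigma_1^2|\mathrm{Rm}|^2.\tag{3.3}$$

**Lemma 3.2.** Let $w=(t^{-1}+5V)^{-1}$. Then

- (a) $\square(w^2|\nabla Z|^2)\le2t|\nabla Z|^2-w^2|\nabla^2Z|^2$;
- (b) $\square(w^3|\mathrm{Rm}|^2)\le3w^2|\mathrm{Rm}|^2$;
- (c) $\square(t^{-2}w^4|\mathrm{Rm}|^2)\le2t^{-2}w^3|\mathrm{Rm}|^2$.

*Proof.* Put $z=5Vw\in[0,1]$. Then $w=t(1-z)$ and $\partial_tw=(1-z)^2$. We compute in (C′). In (F′) the terms containing $r$ are absent.

Since $\Delta V\le0$, we have $\Delta w\ge2|\nabla w|^2/w$. Also $\partial_rw=2zw/r$. Thus
$$\square w^k\le k(1-z)^2w^{k-1}-4k(k+1)z^2w^k/r^2.\tag{3.4}$$

On the cone $\nabla_{\partial_r}\mathrm{Rm}=-2\mathrm{Rm}/r$, which contributes $4|\mathrm{Rm}|^2/r^2$ to $|\nabla\mathrm{Rm}|^2$. Differentiating $\mathrm{Rm}(\partial_r,\cdot,\cdot,\cdot)=0$ along the link gives a further $|\mathrm{Rm}|^2/r^2$ for each of the four slots. So $|\nabla\mathrm{Rm}|^2\ge8|\mathrm{Rm}|^2/r^2$.

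Since $\Delta r^{-4}=(24-4n)r^{-6}$, evaluating (3.1) at a maximum of $|\mathrm{Rm}|$ on the link gives $24-4n\ge16-10\kappa$. Hence $\kappa\ge6/5$.

For (a), (3.1) and (3.4) give
$$\square(w^2|\nabla Z|^2)\le w\big[2(1-z)^2+\tfrac45z\big]|\nabla Z|^2+w^2\Big[-2|\nabla^2Z|^2+\frac{16z}r|\nabla Z||\nabla^2Z|-\frac{24z^2}{r^2}|\nabla Z|^2\Big].$$
The last bracket is at most $-|\nabla^2Z|^2+40z^2r^{-2}|\nabla Z|^2$. Moreover $40z^2w/r^2=8z^3/\kappa\le\frac{20}3z^3$. Using $z^2(1-z)\le\frac4{27}$, the total coefficient of $|\nabla Z|^2$ is at most
$$t(1-z)\big[2(1-z)^2+\tfrac45z+\tfrac{20}3z^3\big]\le t\big[2(1-z)+\tfrac45z+\tfrac{80}{81}z\big]\le2t.$$

For (b) and (c), use $\partial_r|\mathrm{Rm}|^2=-4|\mathrm{Rm}|^2/r$ to get
$$\square(w^k|\mathrm{Rm}|^2)\le w^{k-1}\big[k(1-z)^2+2z\big]|\mathrm{Rm}|^2-\frac{4w^k}{r^2}\big[k(k+1)z^2-4kz+4\big]|\mathrm{Rm}|^2.$$
The last bracket equals $(kz-2)^2+kz^2\ge0$. Now (b) follows from $3(1-z)^2+2z\le3$, and (c) follows from $4(1-z)^2+2z-2(1-z)\le2$. ∎

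### Proof of Proposition 3.1

**Step 1: a subsolution.** Take $u_0\in C_c^\infty(M;\mathbb R^n)$ and $u=\int Ku_0\,dy$. Set
$$G=|u|^2+t\big(|Z|^2+2\|Z\|_1-n\big)+w^2|\nabla Z|^2+\tfrac1{10}w^3|\mathrm{Rm}|^2.$$
Put $q=\frac13w^2|\mathrm{Rm}|^2$, so $q\le\frac1{75}$. By (3.2), (3.3) and Lemma 3.2(a),(b),
$$\square G\le-\sum_i(1-\sigma_i)^2-q\sigma_1^2+\tfrac9{10}q\le-\frac q{1+q}+\tfrac9{10}q\le0.$$
By (H1), $G=|u|^2+O(t)$ uniformly on $M$. Applying (H2) to $G-\int K|u_0|^2dy$ gives
$$G(x,t)\le\int K(x,t;y)\,|u_0(y)|^2\,dy.\tag{3.5}$$

**Step 2: Fisher information.** Fix $(x,t)$ and identify $\mathbb R^n$ isometrically with $T_xM$. At this point $|Z|^2\ge2\operatorname{tr}Z-n$ and $\|Z\|_1\ge\operatorname{tr}Z$. Also $\operatorname{tr}Z=\int\langle u_0,\nabla_xK\rangle\,dy$. So (3.5) implies
$$\int\big(4t\langle u_0,\nabla_xK\rangle-K|u_0|^2\big)\,dy\le2nt-\tfrac1{10}w^3|\mathrm{Rm}|^2.$$
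Choose $u_0=2t\chi(y)\nabla_x\log K(x,t;y)$, with compactly supported cutoffs $\chi$ increasing to $1$. The left side becomes $4t^2\int(2\chi-\chi^2)|\nabla_xK|^2/K\,dy$. By monotone convergence,
$$\int\frac{|\nabla_xK|^2}K\,dy\le\frac n{2t}-\frac{w^3}{40t^2}|\mathrm{Rm}|^2.\tag{3.6}$$

**Step 3: entropy.** In the variables $(x,t)$ we have $\square(-K\log K)=|\nabla_xK|^2/K$. Integrate in $y$ over compact sets exhausting $M$. By (3.6) and the locally uniform convergence in (H1),
$$\square\mathcal N\le-\frac{w^3}{40t^2}|\mathrm{Rm}|^2$$
in the viscosity sense. By Lemma 3.2(c), the function
$$U=\mathcal N+\frac{w^4}{80t^2}|\mathrm{Rm}|^2$$
is a subsolution. Since $\mathcal N\le0$, we have $U\le\min(1,t^2V^2)$. Then (H2) gives $U\le0$, which is the proposition. ∎

At a point where $|\mathrm{Rm}|=V$ and $t=1/(5V)$, Proposition 3.1 says
$$\mathcal N\le-\frac1{25\cdot80\cdot16}=-\varepsilon_0.\tag{3.7}$$

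### Proof of Theorem B

**(1)** We may assume $\nu_*=\inf_t\nu(g(t))>-\infty$. As in (2.6), choose points $(x_j,t_j)$ with $Q_j=|\mathrm{Rm}|(x_j,t_j)>0$ and
$$|\mathrm{Rm}|\le(1+1/j)Q_j\quad\text{on }B_{g(t_j)}\big(x_j,jQ_j^{-1/2}\big)\times[t_j-j/Q_j,\,t_j].$$
The selection stops, because otherwise it produces a Cauchy sequence for $g(t)+dt^2$ along which the curvature is unbounded.

Rescale so that $Q_j=1$ and $t_j=0$. The lower bound on $\nu$ gives noncollapsing [28]. By Shi's estimates and Hamilton's compactness theorem, a subsequence converges to a complete ancient flow with $|\mathrm{Rm}|\le1$, with equality at the base point at time $0$.

The inequality $\nu\ge\nu_*$ passes to the limit, because it is scale invariant and is tested on compactly supported functions. So the limit has bounded geometry. Applying (H3) and (3.7) on the time interval $[-1/5,0]$ gives $\nu_*\le-\varepsilon_0$.

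**(2)** A complete flat manifold other than $\mathbb R^n$ has asymptotic volume ratio zero. So assume the manifold is nonflat and the ratio $v$ is positive. The sharp logarithmic Sobolev inequality under $\operatorname{Ric}\ge0$ [5] gives $\nu(g)\ge\log v$. Apply (1) to the static flow.

**(3)** Li and Wang [26] proved, without curvature assumptions, that $\nu(g)=\log\int(4\pi)^{-n/2}e^{-f}$. It remains to check that the associated flow $g(t)=|t|\phi_t^*g$, $t<0$, is complete in our sense. Here $\partial_t\phi_t=\nabla f/|t|$.

The potential $f$ is proper, and $|\nabla f|^2\le f$ because $R\ge0$ (see [8]). For $f_t=f\circ\phi_t$ we get
$$0\le\partial_tf_t=|\nabla f_t|^2_{g(t)}\le f_t/|t|.$$
Thus $\log(1+f_t)$ is proper and Lipschitz for $g(t)+dt^2$ over compact time intervals. The flow is therefore complete, and (1) applies.

**(4)** If $\Gamma$ has constant curvature, it is a nontrivial quotient of $S^m$, and its volume ratio is at most $1/2$. Otherwise $m\ge4$, and the cone over $\Gamma$ is in setting (C′). Then (H3) and (3.7) give $\log\theta\le-\varepsilon_0$. ∎
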